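\documentclass[12pt]{amsart}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\WW}{\mathcal W}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\YY}{\mathcal Y}
\newcommand{\BB}{\mathfrak B}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Br}{Br}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title[Unramified $A_n$-extensions of a fixed number field]{A number field with unramified $A_{\lowercase{n}}$-extensions for infinitely many $\lowercase{n}$}
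\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a number field which has an everywhere unramified Galois extension with alternating group $A_n$ for infinitely many $n$. Whether such a field exists was asked by Leshin.
\end{abstract}
\maketitle

\tableofcontents

Let $K$ be a number field. By Hermite's theorem $K$ has only finitely many unramified extensions of each degree, and by class field theory it has only finitely many abelian ones. It may nevertheless have infinitely many unramified extensions, as Golod and Shafarevich showed \cite{GS64}. Their examples are towers built from abelian steps. At the opposite extreme are the extensions of degree $n$ whose Galois closure has group $A_n$, which have no intermediate fields at all. The problem we consider is whether a single field can have unramified extensions of this kind for infinitely many $n$.

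If the base field may depend on $n$, the answer is classical: for each $n$ infinitely many quadratic fields have an unramified $A_n$-extension \cite{Uc70,Ya70,Ke12}. The question for a fixed base field was raised by Leshin \cite{Le13}. Infinite unramified extensions which are not prosolvable were constructed by Maire \cite{Ma00}, but they are class field towers over a finite extension. The problem remains difficult if ramification is allowed at a fixed finite set of primes. The mass heuristic then predicts only finitely many extensions of $\Q$ with alternating or symmetric group. Roberts and Venkatesh \cite{RV15} conjectured that this prediction is wrong. They proved that many Hurwitz covers, which have good reduction outside a fixed set of primes, have alternating or symmetric monodromy. To deduce their conjecture one needs a form of Hilbert's irreducibility theorem for integral points. To reach unramified extensions one must in addition remove the wild ramification of all these covers by one and the same base change.

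Our main result answers Leshin's question.

\begin{theorem}\label{thm:main}
There is a number field $K$ such that, for infinitely many $n$, $K$ has a Galois extension with group $A_n$ which is unramified at all places.
\end{theorem}

The extensions are obtained by base change from $\Q$, where we have a more precise statement.

\begin{theorem}\label{thm:Q}
There exist a finite set $S$ of primes, finite extensions $F_p/\Q_p$ for $p\in S$, and a sequence of Galois extensions $L_i/\Q$ with the following properties.
\begin{enumerate}[label=(\roman{*})]
\item $\Gal(L_i/\Q)$ is $A_{n_i}$ or $S_{n_i}$, and $n_i\to\infty$.
\item $L_i$ is unramified at every prime $p\notin S$.
\item $L_iF_p/F_p$ is unramified for every $p\in S$.
\end{enumerate}
\end{theorem}

In particular, the orders of all inertia groups of the $L_i$ are bounded independently of $i$. The compositum of the extensions in Theorem~\ref{thm:main} with $n\ge5$ is an unramified extension of $K$ whose group is an infinite product of alternating groups.

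\begin{rem}
Leshin mentions real quadratic fields as possible base fields. Our field $K$ is totally imaginary and has very large degree, and we prove nothing about quadratic fields. Also, the set $S$ comes out of the construction, whereas the conjecture of \cite{RV15} concerns prescribed sets of primes. The proof uses the classification of finite simple groups, through the fact that a $6$-transitive group is alternating or symmetric.
\end{rem}

Here is an outline of the argument. We fix a finite simple group $G$, a number $k$, and a tower of Galois covers $\pi_i:Y_i\to\PP^1$ over $\Q$. We consider the $G$-covers of $Y_i$ branched along the fibres of $\pi_i$ over $2k$ variable points. They form finite \'etale covers, of growing degree, of a configuration space which does not depend on $i$.

The tower is constructed in Section~\ref{sec:tower} by the Golod--Shafarevich method. At the primes dividing $|G|$, all the $Y_i$ are glued from copies of finitely many rigid analytic pieces. In Section~\ref{sec:monodromy} we show that our covers of the configuration space, taken modulo the deck group of $\pi_i$, have a component over $\Q$ with alternating or symmetric monodromy. This does not follow from \cite{RV15}, because the points in a fibre of $\pi_i$ can only be moved all at once. In Section~\ref{sec:local} we use the local structure of the tower to absorb the ramification at each prime in an extension independent of $i$. Section~\ref{sec:special} shows that this uniformity also produces a single rational point at which none of the monodromy groups drops. The theorems are deduced in Section~\ref{sec:proof}.

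\section{Preliminaries}\label{sec:prelim}

\subsection{The group $G$ and its covers}
Throughout, $G$ is the Mathieu group $M_{11}$. It is simple of order $7920$, its outer automorphism group and Schur multiplier are trivial, and its involutions form a single conjugacy class $C$ \cite{Atlas}. Let $P=\{2,3,5,11\}$ be the set of primes dividing $|G|$.

Let $X$ be a smooth projective geometrically connected curve over a field $E$ of characteristic $0$, and $\Sigma\subseteq X$ a reduced divisor. We write $\Cov(X,\Sigma)$ for the set of isomorphism classes of $G$-torsors on $(X\smallsetminus\Sigma)_{\bar E}$ whose local monodromy at each point of $\Sigma$ lies in $C$. We call them $G$-covers; they need not be connected. The set $\Cov(X,\Sigma)$ is finite, and $\Gal(\bar E/E)$ acts on it.

The Artin braid group $\Br_l$ acts on $C^l$ in the usual way. This action preserves the product of a tuple and the subgroup it generates. It commutes with simultaneous conjugation, which we write as $w\mapsto gw$.

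\begin{lemma}\label{lem:CP}
Let $l$ be sufficiently large and $r\le6$. Let $v_1,\dots,v_r\in C^l$ be pairwise non-conjugate tuples, each of which generates $G$, and let $v_1',\dots,v_r'$ be a second such family. If $v_j$ and $v_j'$ have the same product for every $j$, then some braid maps each $v_j$ to $v_j'$.
\end{lemma}

\begin{proof}
The argument is that of \cite{DT06,RV15}. Since all automorphisms of $G$ are inner, Hall's lemma shows that each family is a generating $l$-tuple of $G^r$ with entries in the conjugacy class $C^r$. The Conway--Parker theorem says that, for a perfect group with trivial Schur multiplier and $l$ large, $\Br_l$ is transitive on the generating $l$-tuples with entries in a given class and with given product \cite[Appendix]{FV91}, \cite[Theorem 3.1]{Wo21}. Apply this to $G^r$.
\end{proof}

\subsection{Covers over non-archimedean fields}
For a prime $p$ let $E_p$ be the completion of $\Q(t)$ for the $p$-adic Gauss norm, and let $\mathbf C_p$ be the completion of an algebraic closure of $E_p$. It contains $\C_p$. Unramified extensions are required to have separable residue field extensions.

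\begin{lemma}\label{lem:tame}
Let $p\notin P$ and let $E$ be a finite extension of $\Q_p$ or $E_p$, with uniformizer $\varpi$. Suppose that $X$ has genus at least $2$ and a semistable model over $\OO_E$ in which the closure of $\Sigma$ is \'etale over $\OO_E$ and lies in the smooth locus. Then the inertia group of $E(\varpi^{1/|G|})$ acts trivially on $\Cov(X,\Sigma)$. If the model is smooth, the inertia group of $E$ acts trivially.
\end{lemma}

\begin{proof}
The sets $\Cov(X,\Sigma)$ are the fibres of a finite \'etale cover of the moduli stack $\mathcal M_{g,r}$ over $\Z[1/|G|]$ \cite[XIII, \S2]{SGA1}. This gives the last assertion. In general, our model defines a point of $\overline{\mathcal M}_{g,r}$ over the strict henselization of $\OO_E$. The boundary is a relative normal crossings divisor. The monodromy around each of its branches is a Dehn twist, whose $|G|$-th power acts trivially on $G$-covers. By Abhyankar's lemma \cite[XIII, \S5]{SGA1} the cover is therefore trivialized, \'etale locally on $\overline{\mathcal M}_{g,r}$, by the $|G|$-th roots of the equations of the branches. At our point these roots lie in $E^{\rm ur}(\varpi^{1/|G|})$.
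\end{proof}

For $p\in P$ we use instead a theorem of L\"utkebohmert \cite[\S2]{Lu93}; see also \cite[\S2.4]{Ra05}. Call a cover of a circle $\{|x-a|=r\}$ \emph{Kummer} if it is a disjoint union of covers obtained by extracting a root of $x-a$.

\begin{lemma}[L\"utkebohmert]\label{lem:Lu}
There is an integer $b\ge1$ such that for $p\in P$ and $r\in p^{\Z}$, every $G$-torsor on the annulus $\{p^{-b}r\le|x|\le p^br\}$ over $\mathbf C_p$ is Kummer on the circle $\{|x|=r\}$.
\end{lemma}

We fix such a $b$ and put $c=2b+6$.

A finite \'etale cover of a curve over $\C_p$ is called \emph{topological} if it splits completely over every point of the Berkovich analytification. These covers correspond to the finite covering spaces of the underlying topological space. For a smooth projective curve that space retracts onto a finite graph, and connected affinoids in $\PP^1$ are contractible \cite[Chapter 4]{Be90}. We shall often use that $1+u$ has an analytic square root where $|u|<p^{-2}$.

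\subsection{Two criteria}\label{sec:criteria}
The \emph{Golod--Shafarevich criterion} \cite{GS64,Er12} concerns a pro-$2$ group with $d$ generators and with relations of depths $\delta_j\ge2$ in the Zassenhaus filtration. It says that the group is infinite if $1-d\tau+\sum_j\tau^{\delta_j}<0$ for some $0<\tau<1$. A $2^e$-th power has depth at least $2^e$.

The \emph{Borel--Dwork criterion} \cite{Dw60} concerns a power series over $\Q$ whose coefficients are $p$-integral for all $p$ outside a finite set $T$. It says that the series is a rational function if the product of its complex radius of convergence and its $p$-adic radii of convergence, $p\in T$, exceeds $1$.

\section{A tower of curves over $\Q$}\label{sec:tower}

Infinite towers of geometrically connected curves over $\Q$ with a totally split point were obtained from the Golod--Shafarevich criterion by Keller and Pagano \cite{KP26} and by Chenal \cite{Ch26}. We need a tower with particular local properties, so we give a complete construction. The use of $p$-adically close pairs of branch points goes back to Harbater \cite{Ha87}, and the addition of deep relations follows \cite{HMR21}.

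\begin{proposition}\label{prop:tower}
There exist a finite set $A$ of positive multiples of $330$, of even cardinality at least $6$, and a tower $\dots\to Y_1\to Y_0\to\PP^1$ of smooth projective geometrically connected curves over $\Q$ with the following properties.
\begin{enumerate}[label=(\roman{*})]
\item\label{T1} $Y_0$ is the curve $y^2=f(x)$, where $f(x)=\prod_{a\in A}(x-a)$. Each $\pi_i:Y_i\to\PP^1$ is Galois over $\Q$, with group $\Gamma_i$, and $|\Gamma_i|\to\infty$. The covers $Y_i\to Y_0$ are \'etale, and all points above $\infty$ are rational.
\item\label{T2} For all $p$ outside a finite set, every $Y_i$ has a smooth model which is finite over $\PP^1_{\Z_p}$ and \'etale outside the closure of $A$.
\item\label{T3} For every $p\notin P$ there are an index $i_0$ and a projective model $\YY$ of $Y_{i_0}$ over $\Z_p$ such that $Y_i\to Y_{i_0}$ extends to a finite \'etale cover of $\YY$ for all $i\ge i_0$.
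\item\label{T4} For every $p\in P$ the covers $Y_i\to Y_0$ are topological over $\C_p$. Moreover, $A$ is a disjoint union of pairs $\{a,a'\}$, called $p$-pairs, such that
\begin{equation}\label{eq:pairs}
|a-a''|_p\ge p^c|a-a'|_p\qquad\text{for all }a''\in A\smallsetminus\{a,a'\}.
\end{equation}
\end{enumerate}
\end{proposition}

We begin with the branch points.

\begin{lemma}\label{lem:points}
For every large $N$ there are disjoint sets $A_s$ of $16$ positive multiples of $330$, indexed by a set $I$ with $|I|\ge N/109$, such that $A=\bigcup_{s\in I}A_s$ has the following properties. Its largest element is $O(N)$, and for every $p\in P$ each $A_s$ is a disjoint union of pairs satisfying \eqref{eq:pairs}.
\end{lemma}

\begin{proof}
Write $P=\{p_1,\dots,p_4\}$. Let $q_j$ be the least power of $p_j$ exceeding $N$, and put $d_j=330^jp_j^cq_j$. For $1\le s\le N$ let
\[
A_s=\Big\{330\Big(s+\sum_{j=1}^4\epsilon_jd_j\Big)\ \Big|\ \epsilon_j\in\{0,1\}\Big\}.
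\]
The $p_j$-pairs are obtained by varying $\epsilon_j$ alone. It suffices to choose $I\subseteq\{1,\dots,N\}$ such that
\[
s-s'+\sum_{l\ne j}\eta_ld_l\not\equiv0\pmod{q_j}
\]
for all $j$, all $s,s'\in I$ and all $\eta_l\in\{0,\pm1\}$, unless $s=s'$ and all $\eta_l$ vanish. If $s=s'$ this is automatic for large $N$, since $d_l$ has $p_j$-adic valuation $l$ when $l\ne j$. For a given $s$ the remaining conditions exclude at most $4\cdot27$ values of $s'$, because $q_j>N$. So $I$ can be chosen greedily.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tower}]
Take $A$ from Lemma~\ref{lem:points}, let $m=|A|=16|I|$, and let $S_0$ be the set of primes up to $\max A$. Then $|S_0|=o(m)$ as $N\to\infty$.

Let $\mathcal K\subseteq\bar\Q((1/x))$ be the maximal pro-$2$ extension of $\bar\Q(x)$ which is unramified outside $A$ and has ramification indices at most $2$. Its group is the pro-$2$ group
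\[
\Delta=\Big\langle x_a,\ a\in A\ \Big|\ x_a^2=1,\ \prod_ax_a=1\Big\rangle .
\]
The action of $G_\Q=\Gal(\bar\Q/\Q)$ on coefficients gives $\Gal(\mathcal K/\Q(x))=\Delta\rtimes G_\Q$. The group $G_\Q$ acts trivially on the Frattini quotient of $\Delta$, so it acts on $\Delta$ through a pro-$2$ group. By the specialization theorem \cite[XIII, \S2]{SGA1} this action is unramified at all $p\notin S_0$. Its image is therefore topologically generated by $|S_0|+1$ elements $\sigma_j$.

Let $\Delta'\subseteq\Delta$ be the subgroup of index $2$ belonging to $Y_0$. It is the pro-$2$ fundamental group of $Y_{0,\bar\Q}$ and has $m-2$ generators. For $p\in P$ fix an embedding $\bar\Q\subseteq\C_p$. The topological covers of $Y_0$ define a quotient $\Delta'/N_p$, which is a free pro-$2$ group. The quotient map has a section, so $N_p$ is normally generated by $m-2$ elements.

Let $\Pi_0$ be the quotient of $\Delta$ by the closed normal subgroup generated by the $N_p$ and by all $\sigma_j(x_a)x_a^{-1}$. Its relation rank $r$ satisfies
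\[
r\le m+1+4(m-2)+m(|S_0|+1)\le m(|S_0|+6).
\]
To bound its generator rank $d$ from below, put $f_s=\prod_{a\in A_s}(x-a)$. Let $p\in P$. At any point of the Berkovich line over $\C_p$ we have $|x-a|>p^2|a-a'|$ for all but at most one $p$-pair, and for such pairs $(x-a)(x-a')$ is locally a square. Hence $f_s$ or $f/f_s$ is locally a square, and the double cover of $Y_0$ defined by $\sqrt{f_s}$ is topological. The quadratic characters of $\Delta$ attached to the $f_s$ therefore factor through $\Pi_0$, so $d\ge m/16$. We fix $N$ so large that $r<d^2/4$.

The projection $\Delta\to\Pi_0$ is invariant under $G_\Q$. It thus extends to a homomorphism $\Delta\rtimes G_\Q\to\Pi_0$ which is trivial on $G_\Q$. This gives a Galois extension of $\Q(x)$ with group $\Pi_0$ inside $\Q((1/x))$.

For $p\notin P$ choose a regular projective model $\mathcal X_p$ of $\PP^1$ over $\Z_{(p)}$ on which the special fibre and the closure of $A$ form a divisor with strict normal crossings. For $p\notin S_0$ take $\mathcal X_p=\PP^1_{\Z_{(p)}}$. Since $p$ is odd, our extension is tamely ramified along this divisor, and the inertia group of each component is procyclic. If $p\notin S_0$, the inertia group of the special fibre is trivial. Indeed, by Abhyankar's lemma each finite layer is given, \'etale locally at the point $(p,1/x)$, by a root of $p$, whereas the section $\infty$ splits completely.

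For each of the finitely many components of the special fibres of the $\mathcal X_p$ with $p\in S_0\smallsetminus P$, choose a generator of an inertia group. Let $\Pi$ be the quotient of $\Pi_0$ by the $2^e$-th powers of these elements. For $\tau=2/d$ we have $1-d\tau+r\tau^2<0$, so $\Pi$ is infinite when $e$ is large. Let the $Y_i$ correspond to a descending chain of open normal subgroups of $\Pi$ with trivial intersection, starting with that of $Y_0$.

Properties \ref{T1} and \ref{T4} hold by construction, and \ref{T2} follows from Abhyankar's lemma for $p\notin S_0$. Now let $p\notin P$. By the same lemma, the inertia group at any point above $\mathcal X_p$ is generated by the commuting inertia groups of at most two components through that point. So these groups are finite and lie in finitely many conjugacy classes of $\Pi$. For $i_0$ large they all inject into $\Gamma_{i_0}$. The normalization of $\mathcal X_p$ in $Y_i$ is then \'etale over its normalization in $Y_{i_0}$ for all $i\ge i_0$. This proves \ref{T3}.
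\end{proof}

\section{Alternating monodromy}\label{sec:monodromy}

Fix a large integer $k$, depending only on $G$. Let $\WW\subseteq C^k$ be the set of tuples which generate $G$ and have product $1$. Let
\[
U=\{(t_1,\dots,t_{2k})\in(\A^1\smallsetminus A)^{2k}\mid t_j\ne t_l\text{ for }j\ne l\},
\]
a variety over $\Q$. In this section $\pi:Y\to\PP^1$ is one of the covers $\pi_i$, with group $\Gamma$ of order at least $3$. A point of $U$ defines the divisor $\Sigma=\pi^{-1}\{t_1,\dots,t_{2k}\}$, and the sets $\Omega=\Cov(Y,\Sigma)$ are the fibres of a finite \'etale cover of $U$. The group $\Gamma$ acts on this cover, so the arithmetic fundamental group $\pi_1(U)$ acts on $\Omega/\Gamma$.

\begin{proposition}\label{prop:monodromy}
There is a $\pi_1(U)$-stable subset $B\subseteq\Omega/\Gamma$ with $|B|\ge|\WW|^{|\Gamma|}$ such that the image of $\pi_1(U(\C))$ in $\Sym(B)$ contains $\Alt(B)$.
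\end{proposition}

A braid acts in the same way on all sheets of $Y$. To act on a single sheet we use half of the points to label the sheets, and we combine tests on the labels by taking commutators. This device is familiar from branching programs \cite{Ba89} and from groups of reversible cellular automata \cite{Sa22}.

\subsection{Braids in a disc}

\begin{lemma}\label{lem:gate}
Let $z\in\WW$ and $\varphi\in\Alt(\WW)$. There is an element of $\Br_{2k}$ which maps $(gw,gz)$ to $(g\varphi(w),gz)$ for all $w\in\WW$ and $g\in G$, and fixes all other elements of $C^{2k}$. The same holds with the two halves of the tuple interchanged.
\end{lemma}

\begin{proof}
For a conjugacy class $\kappa$ of $G$ let $X_\kappa$ be the set of $G$-orbits of generating tuples in $C^{2k}$ with product in $\kappa$. These orbits are free. As $k\to\infty$ the product of a random tuple becomes equidistributed in $G$, and only $O((|C|-1)^{2k})$ tuples fail to generate. Thus
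\[
|X_\kappa|\sim|\kappa|\,|C|^{2k}/|G|^2 .
\]
For large $k$, the set $X_1$ is therefore smaller than every other $X_\kappa$, and larger than the set of non-generating tuples. By Lemma~\ref{lem:CP} the action of $\Br_{2k}$ on $X_\kappa$ is $6$-transitive, so its image contains $\Alt(X_\kappa)$ \cite{Ca81}.

Consider the image of $\Br_{2k}$ acting on the tuples which do not lie over $X_1$. Each of its composition factors is a group $\Alt(X_\kappa)$ with $\kappa\ne1$, or a section of $G$, or a section of a symmetric group of degree less than $|X_1|$. None of them is $\Alt(X_1)$. Hence the braids which fix all these tuples still induce every even permutation of $X_1$. Similarly, $A_8$ is not a composition factor of any subgroup of a power of $G$. So for every $X\subseteq X_1$ with $|X|=8$, the braids which move only tuples over $X$ induce every even permutation of $X$.

Take two such sets meeting in a single orbit $Gv$, and braids $\beta,\beta'$ supported over them which move that orbit. Their commutator acts on $C^{2k}$ as the product of the $3$-cycles $(gv,\,g\beta v,\,g\beta'v)$, $g\in G$. By conjugating it and using Lemma~\ref{lem:CP} with $r=3$, we obtain the corresponding permutation for any three pairwise non-conjugate tuples over $X_1$. The tuples $(w,z)$, $w\in\WW$, are pairwise non-conjugate, and $\varphi$ is a product of $3$-cycles. The lemma follows.
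\end{proof}

\subsection{Acting on one sheet}
Let $D_1,D_2\subseteq\C$ be the closed discs of radius $1/3$ around $0$ and $1$, and let $D$ be their convex hull. It does not meet $A$. As base point of $U$ we take
\begin{equation}\label{eq:base}
t_j=ju,\qquad t_{k+j}=1+ju\qquad(1\le j\le k),
\end{equation}
with $u>0$ small. Let $\BB$ be the group of all braids on these $2k$ points in $\C\smallsetminus A$. It contains $\Br_{2k}$, the braid group of $D$, and it contains $\pi_1(U(\C))$ as a normal subgroup with quotient $S_{2k}$. It acts on $\Omega$ by lifting isotopies to $Y$.

Let $*$ be the lowest point of $D_1$. Choose standard loops from $*$ around the $t_j$, the last $k$ of which run along the lower edge of $D$ to the lowest point of $D_2$. A \emph{frame} of a $G$-cover is a point $\xi$ of the cover above some $y\in\pi^{-1}(*)$. Lifting the standard loops at $y$ gives a monodromy tuple
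\[
(w(\xi),z(\xi))\in C^k\times C^k .
\]
Changing the frame above $y$ conjugates this tuple. The group $\Br_{2k}$ acts simultaneously on the tuples of all sheets and does not change the cover outside $\pi^{-1}(D)$.

Suppose that a cover is trivial outside the discs above $D_1$ and $D_2$. A trivialization gives a frame above each point of $\pi^{-1}(*)$, a set which we identify with $\Gamma$. The cover is then described by two families $w=(w_q)_{q\in\Gamma}$ and $z=(z_q)_{q\in\Gamma}$ of tuples in $C^k$ with product $1$. We write $[w,z]$ for its class in $\Omega/\Gamma$. Two pairs have the same class exactly when they lie in one orbit of $G\times\Gamma$, acting by conjugation and translation. Call a family in $\WW^\Gamma$ \emph{free} if its stabilizer in $G\times\Gamma$ is trivial.

\begin{lemma}\label{lem:sheet}
Let $z\in\WW^\Gamma$ be free, $q\in\Gamma$ and $\varphi\in\Alt(\WW)$. There is an element of $\BB$ which replaces $w_q$ by $\varphi(w_q)$ in every $[w,z]$ with $w_q\in\WW$, and fixes all other elements of $\Omega/\Gamma$. The same holds with the roles of $w$ and $z$ interchanged.
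\end{lemma}

\begin{proof}
By symmetry it suffices to prove the first assertion. The \emph{exterior} of a cover is its restriction to the complement of the open discs above $D_1$. Let $\EE$ be the finite set of framed exteriors, up to isomorphisms covering an element of $\Gamma$. The group $G$ acts on $\EE$ by changing the frame.

Let $\Phi:\EE\to\Alt(\WW)$ satisfy $\Phi(g\varepsilon)=g\Phi(\varepsilon)g^{-1}$. It defines a permutation of $\Omega/\Gamma$ as follows. Given a cover, choose a frame $\xi$ on each sheet, and let $\varepsilon$ be the resulting framed exterior. If $w(\xi)\in\WW$, replace this tuple by its image under $\Phi(\varepsilon)$. The exterior is not changed, so products of functions give products of permutations. Let $\FF$ be the group of those $\Phi$ whose permutation is induced by an element of $\BB$.

Let $\varepsilon_0$ be the exterior of the covers $[w,z]$, framed on the sheet $q$. As $z$ is free, the frames on the other sheets give elements outside $G\varepsilon_0$. It therefore suffices to find $\Phi\in\FF$ which equals $\varphi$ at $\varepsilon_0$ and $1$ outside $G\varepsilon_0$.

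Let $\gamma$ be a loop in $\C\smallsetminus(A\cup D_1)$ based at $1$. Shrinking $D_2$, sliding it along $\gamma$ and expanding it again gives a braid $s_\gamma$. Its lift to $Y$ is the identity above $D_1$ and permutes the discs above $D_2$. So $s_\gamma$ acts on $\EE$, and we put $z_\gamma(\varepsilon)=z(s_\gamma^*\varepsilon)\in C^k$. This is a conjugate of the $z$-tuple on the sheet at the end of the lift of $\gamma$. Every sheet is reached by some $\gamma$.

We claim that
\begin{equation}\label{eq:separate}
z_\gamma(\varepsilon)=z_\gamma(\varepsilon_0)\ \text{ for all }\gamma\qquad\Longrightarrow\qquad\varepsilon=\varepsilon_0 .
\end{equation}
We may assume that both frames lie on the same sheet. The hypothesis implies that all $z$-tuples of $\varepsilon$ lie in $\WW$. In particular they have product $1$, so the discs above $D_2$ can be filled in trivially. This gives an unbranched $G$-cover $\bar\varepsilon$ of the complement of the open discs above $D_1$. Now $z_\gamma(\varepsilon)$ is the tuple at the end of the lift of $\gamma$, computed in the frame transported along that lift in $\bar\varepsilon$. If the lift is closed, then $z_\gamma(\varepsilon_0)=z(\varepsilon_0)$. The monodromy of $\bar\varepsilon$ along it thus centralizes the generating tuple $z(\varepsilon)$, and is trivial. Every loop is homotopic to such a lift, so $\bar\varepsilon$ is trivial. In the trivialization given by the frame, the $z$-tuples of $\varepsilon$ are the $z_\gamma(\varepsilon)$. This proves \eqref{eq:separate}.

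For $\psi\in\Alt(\WW)$ define
\[
\Phi_{\gamma,\psi}(\varepsilon)=
\begin{cases}
g\psi g^{-1}&\text{if }z_\gamma(\varepsilon)=g\,z_\gamma(\varepsilon_0)\text{ with }g\in G,\\
1&\text{if there is no such }g.
\end{cases}
\]
It lies in $\FF$, because its permutation is a braid from Lemma~\ref{lem:gate} conjugated by $s_\gamma$. In particular, evaluation at $\varepsilon_0$ maps $\FF$ onto $\Alt(\WW)$.

For $\varepsilon\notin G\varepsilon_0$ let $\FF_\varepsilon$ be the kernel of evaluation at $\varepsilon$; it depends only on $G\varepsilon$. We show that $\FF_\varepsilon$ contains a function which is non-trivial at $\varepsilon_0$. If some $z_\gamma(\varepsilon)$ is not conjugate to $z_\gamma(\varepsilon_0)$, take $\Phi_{\gamma,\psi}$ with $\psi\ne1$. Otherwise we may change the frame so that $z(\varepsilon)=z(\varepsilon_0)$. By \eqref{eq:separate} there is $\gamma$ with $z_\gamma(\varepsilon)=g\,z_\gamma(\varepsilon_0)$ and $g\ne1$. Writing $1$ for the constant loop, the function $\Phi_{\gamma,\psi}\Phi_{1,g\psi g^{-1}}^{-1}$ lies in $\FF_\varepsilon$. Its value at $\varepsilon_0$ is $\psi g\psi^{-1}g^{-1}$, which is non-trivial for suitable $\psi$.

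Since $\Alt(\WW)$ is simple, each of the normal subgroups $\FF_\varepsilon$ maps onto it under evaluation at $\varepsilon_0$. Since $\Alt(\WW)$ is perfect, so does their iterated commutator, which lies in all the $\FF_\varepsilon$. This gives the required $\Phi$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:monodromy}}
We first find a $3$-cycle. Choose pairwise non-conjugate $v_0,v,v',v''\in\WW$. Let $\delta\in\WW^\Gamma$ have the value $v$ at $1\in\Gamma$ and $v_0$ elsewhere, and define $\delta'$ likewise with $v'$ in place of $v$. Both families are free, and they lie in different orbits of $G\times\Gamma$. Apply both versions of Lemma~\ref{lem:sheet} with the family $\delta$, with $q=1$ and with $\varphi=(v\ v'\ v'')$. We obtain two permutations of $\Omega/\Gamma$ with supports
\[
\{[w,\delta]\mid w_1\in\{v,v',v''\}\}\qquad\text{and}\qquad\{[\delta,z]\mid z_1\in\{v,v',v''\}\}.
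\]
If $[w,\delta]$ lies in both sets, then $w$ is in the orbit of $\delta$, and the condition on $w_1$ forces $w=\delta$. The supports thus meet in one point. The commutator is therefore a $3$-cycle on $[\delta,\delta]$, $[\delta',\delta]$ and $[\delta,\delta']$.

Let $B$ be the orbit of $[\delta,\delta]$ under the group generated by all $3$-cycles in the image of $\BB$. This group induces $\Alt(B)$ on $B$. It is normal in the image of $\BB$, so an element of $\BB$ which maps one point of $B$ into $B$ preserves $B$.

The elements of Lemma~\ref{lem:sheet} for $z=\delta$ fix $[\delta,\delta']$, and hence preserve $B$. So $[w,\delta]\in B$ for all $w\in\WW^\Gamma$. If $w$ is free, the elements of the lemma for $w$ fix $[\delta,\delta]$ or $[\delta',\delta]$, and they preserve $B$ as well. Consequently
\begin{equation}\label{eq:inB}
[w,z]\in B\qquad\text{for all }w,z\in\WW^\Gamma\text{ with }w\text{ free}.
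\end{equation}
The classes $[\delta,z]$ are distinct, so $|B|\ge|\WW|^{|\Gamma|}$.

Next we show that $\BB$ preserves $B$. The group $\BB$ is generated by the standard generators $\sigma_1,\dots,\sigma_{2k-1}$ of $\Br_{2k}$ and by braids $\tau_a$, $a\in A$. Here $\tau_a$ moves $t_{2k}$ around $a$ along an arc which leaves $D_2$ by the tail of the standard loop and then runs outside $D$. For $j\ne k$ the braid $\sigma_j$ preserves the set in \eqref{eq:inB}. The braid $\sigma_k$ fixes $[\delta,z]$ if the first entry of $z_q$ equals the last entry of $\delta_q$ for every $q$. Such a $z\in\WW^\Gamma$ exists because $C$ is a single class. Finally, $\tau_a$ lifts to a product of half twists in disjoint discs, each containing two points above $t_{2k}$. If $z$ is a constant family, the two monodromies of $[\delta,z]$ in each of these discs are equal, so $\tau_a$ fixes $[\delta,z]$.

Thus $B$ is an orbit of $\BB$, and the image of $\BB$ contains $\Alt(B)$. Since $|B|>2k$, the same is true for the normal subgroup $\pi_1(U(\C))$.

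It remains to show that this orbit is defined over $\Q$. We argue by degeneration, as one does for Harbater--Mumford components \cite{DE06}. Regard \eqref{eq:base} as a $\Q((u))$-point of $U$. This identifies $\Omega$ with the set of $G$-covers over the field of Puiseux series in $u$ over $\bar\Q$. The action of $G_\Q$ on coefficients splits $\pi_1(U)\to G_\Q$, so it suffices to show that this action preserves $B$.

A cover over the Puiseux field has the following reductions at $u=0$. There is one $G$-cover of $Y\smallsetminus\pi^{-1}\{0,1\}$. For each point of $Y$ above $0$ or $1$ there is also a $G$-cover of $\A^1\smallsetminus\{1,\dots,k\}$, in the coordinate $x/u$ or $(x-1)/u$. Their formation commutes with $G_\Q$. Topologically they are the restrictions of the cover, for small $u>0$, to the complement of the discs above $D_1\cup D_2$ and to these discs.

Consider the covers which satisfy three conditions: the first reduction is trivial; all the other reductions are connected; and all but one of the reductions above $0$ are isomorphic, while the remaining one is different. They form a non-empty $G_\Q$-stable set. Each of them has the form $[w,z]$ with $w,z\in\WW^\Gamma$ and $w$ free, so its class lies in $B$ by \eqref{eq:inB}. As $G_\Q$ permutes the orbits of $\pi_1(U(\C))$, it preserves $B$. \qed

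\section{Uniform control of the ramification}\label{sec:local}

We now let $i$ vary and write $\Omega_i$, $\Sigma_i$ and $B_i$ for the objects attached to $Y_i$.

\begin{proposition}\label{prop:local}
Let $p$ be a prime, let $E$ be $\Q_p$ or $E_p$, and let $(t_1,\dots,t_{2k})\in U(E)$. If $p\in P$, assume that $|t_j|=1$ for all $j$. Then there is a finite extension $E'/E$ whose inertia group acts trivially on $\Omega_i=\Cov(Y_i,\Sigma_i)$ for every $i$.
\end{proposition}

\subsection{The primes not dividing $|G|$}
Let $p\notin P$, and take $i_0$ and $\YY$ from Proposition~\ref{prop:tower}\ref{T3}. Over some finite extension $E_1/E$ the curve $Y_{i_0}$ has a semistable model which dominates $\YY$ and in which the points of $\Sigma_{i_0}$ extend to disjoint sections of the smooth locus \cite{Li06}. For $i\ge i_0$, pull back the \'etale cover of $\YY$ to this model. The result is a semistable model of $Y_i$ in which the closure of $\Sigma_i$ is \'etale and lies in the smooth locus. By Lemma~\ref{lem:tame}, adjoining a $|G|$-th root of a uniformizer to $E_1$ gives a field which works for all $i\ge i_0$. A further finite extension takes care of the remaining $i$.

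\subsection{The primes dividing $|G|$}
Let $p\in P$. We shall find $E'$ such that all of $\Gal(\bar E/E')$ acts trivially. Choose a member $a$ of each $p$-pair $\{a,a'\}$, and put $r_a=p^{b+3}|a-a'|$. Define
\begin{align*}
X_a&=\{|x-a|\le r_a\},& X_\infty&=\{|x-a|\ge r_a\text{ for all pairs}\},\\
R_a&=\{|x-a|=r_a\},& R_a^+&=\{p^{-b}r_a\le|x-a|\le p^br_a\}.
\end{align*}
By \eqref{eq:pairs}, the points of $A\smallsetminus\{a,a'\}$ have distance at least $p^{b+3}r_a$ from $a$. Hence the discs $\{|x-a|\le p^br_a\}$ are disjoint. They contain no $t_j$, because $|t_j-a|=1$. The affinoids $X_\infty$ and $X_a$ form an admissible covering of $\PP^1$ with overlaps $R_a$.

We first describe $Y_i$. Over $\C_p$ the polynomial $f$ is a square on $X_\infty$ and on $R_a^+$, and $f/((x-a)(x-a'))$ is a square on $X_a$. So $Y_0$ splits over $X_\infty$ and over $R_a^+$. The preimage $V_a\subseteq Y_0$ of $X_a$ becomes isomorphic to the part $|x-a|\le r_a$ of the conic $y^2=(x-a)(x-a')$, which is an annulus. All these spaces are simply connected. By Proposition~\ref{prop:tower}\ref{T4}, the curve $Y_i$ is therefore a trivial cover of $X_\infty$, of $R_a^+$ and of $V_a$.

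Each sheet above $X_\infty$ contains exactly one of the rational points above $\infty$, so it is defined over $\Q_p$. Each sheet above $V_a$ is the only one which meets a certain sheet above $X_\infty$, so it is defined over $\Q_p$ too. Thus every $Y_i$ is glued over $\Q_p$ from copies of the finitely many affinoids $X_\infty$ and $V_a$, along copies of the circles $R_a$. The gluing maps respect the coordinate $x$.

Consider, over $\mathbf C_p$, the $G$-covers of $X_\infty$ branched only at the $t_j$ and the unbranched $G$-covers of the $V_a$. Call such a cover \emph{standard} if it is Kummer on each copy of $R_a$. A standard cover of $X_\infty$ extends across each $X_a$ by a Kummer cover branched at $a$. A standard cover of $V_a$ extends in the same way to the whole conic, with branch points at infinity. By rigid GAGA the extended covers are algebraic, and their branch loci lie in fixed finite sets. Hence there are only finitely many standard covers, and each has a model over a finite extension of $E$. Choose $E'$ such that these models are defined over $E'$, together with all the finitely many isomorphisms between their restrictions to the circles. This field does not depend on $i$.

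Now take any $\omega\in\Omega_i$. It is unbranched on every sheet above $R_a^+$, so by Lemma~\ref{lem:Lu} it is Kummer on every sheet above $R_a$. Thus $\omega$ is glued from standard covers by isomorphisms over the circles, and all these data are defined over $E'$. By rigid GAGA, $\omega$ has a model over $E'$. Its class is therefore fixed by $\Gal(\bar E/E')$. This completes the proof of Proposition~\ref{prop:local}. \qed

\section{Simultaneous specialization}\label{sec:special}

Hilbert's irreducibility theorem treats finitely many covers at a time, and we need one point which serves for infinitely many. The next proposition is a Lefschetz theorem of the kind proved for arithmetic surfaces by Harbater, Ihara, Bost, and Bost and Charles \cite{Ha88,Ih94,Bo99,BC22}. The idea of deriving such a statement from a rationality criterion comes from these works.

\begin{proposition}\label{prop:special}
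Let $h\in\Z[t]$ be a product of linear polynomials with distinct non-zero roots. Let $\LL_i$ be finite Galois extensions of $\Q(t)$ which are unramified outside $\infty$ and the roots of $h$. Suppose that for every prime $p$ there is a finite extension $E_p'/E_p$, trivial for almost all $p$, such that $\LL_iE_p'/E_p'$ is unramified for all $i$.

Then for every $M\ge1$ there is $t_0\in M\Z$ with $h(t_0)\ne0$ such that the specialization $L_i$ of $\LL_i$ at $t_0$ satisfies $\Gal(L_i/\Q)\simeq\Gal(\LL_i/\Q(t))$ for all $i$. The fields $L_i$ are unramified outside a finite set of primes independent of $i$.
\end{proposition}

\begin{proof}
Let $S_1$ be a finite set of primes containing those with $E_p'\ne E_p$, those up to $2\deg h$, and those dividing $M$, the leading coefficient of $h$ or its discriminant. Choose a multiple $M_1$ of $M$, composed of primes in $S_1$, such that $|h(t_0)|_p=|h(0)|_p$ for all $t_0\in M_1\Z$ and $p\in S_1$.

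If $p\notin S_1$ and $p^2\mid h(t_0)$, then $p^2$ divides one of the linear factors. Among the numbers $t_0=M_1,2M_1,\dots,XM_1$, this happens for at most
\[
\deg h\sum_{p\notin S_1,\ p\ll\sqrt X}\Big(\frac X{p^2}+1\Big)\le\frac X2+O(\sqrt X).
\]
So there are arbitrarily large $t_0\in M_1\Z$ such that $p^2\nmid h(t_0)$ for all $p\notin S_1$. We show that every sufficiently large such $t_0$ works for all $i$.

Let $\mathcal Z\subseteq\LL_i$ be the fixed field of a decomposition group at $t_0$. We must prove that $\mathcal Z=\Q(t)$. The field $\mathcal Z$ has a rational place above $t_0$, which gives an embedding $\mathcal Z\subseteq\Q((t-t_0))$. Let $y\in\mathcal Z$ be integral over $\Z[t]$, and write $y=\sum_{\nu\ge0}c_\nu(t-t_0)^\nu$. We bound the radii of convergence of this series from below.

The complex radius is at least the distance from $t_0$ to the roots of $h$.

Let $p\notin S_1$. By purity of the branch locus, the normalization of $\Z_{(p)}[t]$ in $\LL_i$ is \'etale outside $h=0$. If $p\nmid h(t_0)$, it follows that $L_i$ is unramified at $p$ and that all $c_\nu$ are $p$-integral. Otherwise there is a unique root $\rho$ of $h$ which is congruent to $t_0$, and $t_0-\rho$ has valuation $1$. Let $\OO$ be the completion of the ring of integers of $\Q_p^{\rm ur}$. By Abhyankar's lemma, the normalization of $\OO[[t-\rho]]$ in $\mathcal Z$ is a product of rings $\OO[[(t-\rho)^{1/e}]]$. Our rational place belongs to a factor in which $t_0-\rho$ has an $e$-th root in $\OO$, so $e=1$ for that factor. Hence $y\in\OO[[t-\rho]]=\OO[[t-t_0]]$, and again all $c_\nu$ are $p$-integral.

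Let $p\in S_1$, and put $\partial=d/dt$. This derivation is bounded on $E_p$, and hence on the finite extension $E_p'$: there is $\lambda_p\ge1$ with $|\partial z|\le\lambda_p|z|$ for $z\in E_p'$. The same bound holds on every finite unramified extension of $E_p'$. Indeed, such an extension has an orthonormal basis of powers of an element $\theta$ whose minimal polynomial $F$ has integral coefficients and satisfies $|F'(\theta)|=1$. Differentiating $F(\theta)=0$ gives $|\partial\theta|\le\lambda_p$.

The element $h^\nu\partial^\nu y/\nu!$ therefore has absolute value at most $(p\lambda_p)^\nu$ for every extension of the Gauss norm to $\LL_i$. It is also integral over $\Q[t]$, as one sees from the Puiseux expansions at the roots of $h$. The $j$-th coefficient of its characteristic polynomial is thus a polynomial in $t$ of Gauss norm at most $(p\lambda_p)^{\nu j}$. Evaluating at $t_0$ gives
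\[
|h(t_0)^\nu c_\nu|_p\le(p\lambda_p)^\nu .
\]
So the $p$-adic radius is at least $|h(0)|_p/(p\lambda_p)$, a bound which depends on none of $i$, $y$ and $t_0$.

Once $t_0$ is so large that its distance to the roots of $h$ exceeds $\prod_{p\in S_1}p\lambda_p/|h(0)|_p$, the Borel--Dwork criterion shows that $y\in\Q(t)$. The elements $y$ generate $\mathcal Z$, so $\mathcal Z=\Q(t)$.
\end{proof}

\section{Proof of Theorem \ref{thm:Q} and Theorem \ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:Q}]
The variety $U$ is the complement of finitely many hyperplanes in $\A^{2k}$. Consider a line
\[
t_j=\alpha_jt+\beta_j\quad(1\le j\le2k),\qquad\alpha_j,\beta_j\in\Z,\quad\beta_j\equiv1\pmod{330},
\]
and put $h(t)=\prod_{j<l}(t_j-t_l)\prod_{j}f(t_j)$. These lines are Zariski dense among all parametrized lines. We can therefore choose one for which $h$ has distinct non-zero roots and for which, by the Zariski--Lefschetz theorem, the map
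\[
\pi_1(\C\smallsetminus\{h=0\})\longrightarrow\pi_1(U(\C))
\]
is surjective.

Discard the $i$ with $|\Gamma_i|<3$. Through the generic point of the line, the absolute Galois group of $\Q(t)$ acts on the set $B_i$ of Proposition~\ref{prop:monodromy}. Let $\LL_i$ be the field cut out by this action, and put $n_i=|B_i|$. Then $\Gal(\LL_i/\Q(t))$ is $A_{n_i}$ or $S_{n_i}$, and $n_i\ge|\WW|^{|\Gamma_i|}$ tends to infinity. The extension $\LL_i$ is unramified outside $\infty$ and the roots of $h$.

For $p\in P$ all $t_j$ have Gauss norm $1$. Hence Proposition~\ref{prop:local} with $E=E_p$ provides a field $E_p'$ for every prime $p$. For almost all $p$ the polynomial $h$ has Gauss norm $1$ and Proposition~\ref{prop:tower}\ref{T2} applies. Then every $Y_i$ has a smooth model over $\OO_{E_p}$ in which the closure of $\Sigma_i$ is \'etale, and we can take $E_p'=E_p$ by Lemma~\ref{lem:tame}.

Proposition~\ref{prop:special} with $M=330$ now gives an integer $t_0$, fields $L_i$ and a finite set $S$ which satisfy (i) and (ii). The numbers $\alpha_jt_0+\beta_j$ are units at the primes in $P$. So Proposition~\ref{prop:local} with $E=\Q_p$ applies to the point of $U(\Q)$ given by $t_0$, and yields the fields $F_p$ in (iii).
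\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that each $F_p$ is Galois over $\Q_p$. By Krasner's lemma there is a finite, totally imaginary Galois extension $K/\Q$ whose completions above each $p\in S$ contain $F_p$. We enlarge $K$ so that it contains the finitely many quadratic fields which are unramified at all primes outside $S$.

By (ii) and (iii) of Theorem~\ref{thm:Q}, the extension $L_iK/K$ is unramified at all places. Its group is a normal subgroup of $\Gal(L_i/\Q)$ of index at most $[K:\Q]$. It lies in $A_{n_i}$, because $K$ contains every quadratic subfield of $L_i$. Since $A_{n_i}$ is simple and $n_i\to\infty$, we have $\Gal(L_iK/K)=A_{n_i}$ for all large $i$.
\end{proof}

\end{document}
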